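\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\newcommand{\GR}{\mathrm{GR}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Hilbert--Kunz Multiplicity and Solid Closure in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13D40; Secondary 13A35, 14J17, 14H60}
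\keywords{Hilbert--Kunz multiplicity, solid closure, dagger closure}

\begin{abstract}
We prove that, for any $m$-primary ideal in a two-dimensional affine ring of
characteristic zero, the Hilbert--Kunz multiplicities of the reductions modulo
$p$ converge to a rational number, with error $O(1/p^2)$. We also prove that
solid closure equals dagger closure in two-dimensional complete local domains
with algebraically closed residue field of characteristic zero. The convergence
and the equality were known for homogeneous ideals in graded rings. We remove the
grading by showing that a vector bundle on a punctured surface singularity
acquires a numerically flat prolongation on a finite cover of a resolution.
\end{abstract}

\maketitle

\section{Introduction}

The \textit{Hilbert--Kunz multiplicity} of an $m$-primary ideal $I$ in a
$d$-dimensional local ring $(R,m)$ of characteristic $p$ is
$$
\ehk(I):=\lim_{e\to\infty}\ell(R/I^{[p^e]})/p^{ed},
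$$
where $I^{[p^e]}$ is generated by the $p^e$th powers of the elements of $I$.
The limit exists by a theorem of P.\ Monsky \cite{Mo}, and it measures tight
closure in the way that ordinary multiplicity measures integral closure.

An affine ring of characteristic zero can be reduced modulo almost every prime,
and the resulting multiplicities depend on $p$ in a delicate way. For the maximal
ideal of the cone $x^4+y^4+z^4=0$, one gets $3$ if $p\equiv\pm1\pmod 8$ and
$3+1/p^2$ if $p\equiv\pm3\pmod 8$; see \cite{HM}. Whether such a sequence has a
limit as $p\to\infty$ is a long-standing question; see \cite{BLM}.
V.\ Trivedi \cite{Tr} proved that it does for homogeneous ideals in standard
graded domains of dimension two, and the limit is the rational number studied by
H.\ Brenner \cite{Br}. Limits have also been computed for special families, such
as diagonal hypersurfaces \cite{GM}. To our knowledge, the question has remained
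open for general two-dimensional rings, and even for inhomogeneous ideals in
graded ones.

The theory of closures in characteristic zero stops at the same place. Dagger
closure \cite{HH} and solid closure \cite{Ho} both agree with tight closure in
complete local domains of characteristic $p$. In characteristic zero they differ
in dimension three \cite{Ro,BS2}. In dimension two, Brenner and A.\ St\"abler
\cite{BS} identified them for homogeneous ideals in graded rings.

G.D.\ Dietz \cite{Di} found a way past the homogeneous case for tight closure and
plus closure. He passes to a large graded integral extension $S$ of a graded ring
and shows that only a bounded range of degrees survives in $S/m^nS$. The dual of
$S/m^nS$ is therefore graded. An arbitrary finite length module is then mapped to
this dual and replaced by the homogeneous components of its image. We consider
rings that have no grading to begin with. Our main result is the
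following; the notation is explained in Section \ref{reduction}.
\vspace{3mm}

\noindent\textbf{Theorem \ref{main}.} \textit{Let $R$ be a finitely generated
algebra over an algebraically closed field of characteristic zero, $m$ a maximal
ideal of height two, and $I$ an $m$-primary ideal. There are a rational number
$e_\infty(I)$ and a constant $B$ such that
$$
0\leq \ehk(I_s)-e_\infty(I)\leq B/p^2
$$
for every general reduction $I_s$ of $I$, where $p$ is the characteristic of the
reduction.}
\vspace{3mm}

The quartic shows that the exponent $2$ cannot be improved. We also prove that
solid closure and dagger closure agree for all finitely generated modules over a
two-dimensional complete local domain with algebraically closed residue field of
characteristic zero (Theorem \ref{closure}), and that $e_\infty$ detects this
closure (Corollary \ref{criterion}).

In place of degrees we use orders of vanishing along the exceptional curves of a
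resolution. Theorem \ref{flat} shows that, on a finite cover, these orders can be
assigned to a syzygy module so that its homogeneous pieces are semistable of the
expected slopes. This theorem is the main new ingredient. Two later steps
resemble Dietz's: Lemma \ref{window} bounds the range of
degrees, and Theorem \ref{closure} splits a functional into homogeneous
components. In the final section we use his dual module itself, to show that over
a graded ring homogeneous extensions suffice even for inhomogeneous ideals.

The proof of Theorem \ref{flat} improves a bundle by elementary modifications, a
method due to S.\ Langton \cite{La}. X.\ Chen and S.\ Sun \cite{CS} used it to
obtain nearly semistable prolongations on the blowup of a smooth point. We also
use Kawamata's covering construction \cite{Ka} and parabolic bundles
\cite{Bi,Moc}. What we add is that the minimum over all covers is attained.

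\section{Notation and Background}

Throughout, $k$ is an algebraically closed field. It has characteristic zero,
except that Sections \ref{curves} and \ref{surfaces} and Lemmas \ref{elem},
\ref{window}, and \ref{frob} allow characteristic $p$. We write $q=p^e$, and $F$
is the absolute Frobenius morphism.

\subsection{Reduction to Characteristic $p$}\label{reduction}

Let $R$, $m$, and $I$ be as in Theorem \ref{main}. Choose a finitely generated
subring $A\subseteq k$, a finitely generated $A$-algebra $R_A$, and an ideal $I_A$
that give $R$ and $I$ after base change to $k$. For a closed point $s\in\Spec A$,
let $R_s$ and $I_s$ be the base changes to the algebraic closure of the residue
field of $s$. A statement holds for \textit{general} $s$ if it holds at every
closed point of some dense open set. By Chevalley's theorem, we may enlarge $A$
in proving such a statement. When $A=\zz$, general means that $p\gg0$.

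We use the standard facts that the Hilbert--Kunz multiplicity of a module is
additive on short exact sequences and vanishes on modules of smaller dimension.
Over a domain it is thus proportional to the rank.

\subsection{Solid Closure and Dagger Closure}

Let $(R,m)$ be a complete local domain of dimension two. Let $M$ be the cokernel
of a matrix $\Phi:R^n\to R^h$, and let $\tilde u\in R^h$ lift $u\in M$. The
\textit{forcing algebra} of $u$ is
$$
T:=R[t_1,\ldots,t_n]/(\Phi t-\tilde u).
$$
Let $R^+$ be the integral closure of $R$ in an algebraic closure of its fraction
field. Fix a real valuation $v$ on that algebraic closure which is nonnegative on
$R$ and positive on $m$.

\begin{defn}
The element $u$ lies in the \textit{solid closure} $0_M^\star$ if
$\Hom_R(T,R)\neq0$. It lies in the \textit{dagger closure} $0_M^\dagger$ if
$1\otimes u\in R^+\otimes M$ is killed by elements $a\in R^+$ with $v(a)$
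arbitrarily small. The closures of a submodule $N\subseteq M$ are the preimages
of the closures of zero in $M/N$.
\end{defn}

By \cite{Ho}, the condition $\Hom_R(T,R)\ne0$ is equivalent to $H^2_m(T)\neq0$,
the set $0^\star_M$ is a submodule, and a linear map $M\to M'$ sends $0^\star_M$
into $0^\star_{M'}$.

\subsection{Bundles on Curves}\label{curves}

The \textit{slopes} of a vector bundle $V$ on a smooth projective curve are those
of its Harder--Narasimhan filtration. Twisting down by a point repeatedly gives
\begin{equation}\label{h0}
h^0(V)\leq \rk V\cdot\max\{0,\mu_{\max}(V)+1\}.
\end{equation}
In characteristic zero, semistability is preserved by finite pullback, duals,
tensor products, and symmetric powers. Moreover $V$ is nef if and only if
$\mu_{\min}(V)\geq0$, and $\mu_{\min}(\Sym^nV)=n\mu_{\min}(V)$. See
\cite[Section 6.4]{Laz}. We need two further results.

\begin{thm}[\cite{SB}, \cite{Su}]\label{SB}
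If $V$ is semistable of rank $r$ on a curve of genus $g$ in characteristic $p$,
then $\mu_{\max}(F^*V)-\mu_{\min}(F^*V)\leq(r-1)\max\{0,2g-2\}$.
\end{thm}

\begin{thm}[\cite{CF}]\label{CF}
In characteristic zero, an ample bundle on a curve becomes a quotient of a direct
sum of ample line bundles on some finite cover.
\end{thm}

\subsection{Bundles on Resolved Surfaces}\label{surfaces}

Let $S$ be an excellent normal semilocal domain containing $k$, whose maximal
ideals have height two and residue field $k$. A \textit{resolved surface} over $S$
is a projective birational morphism $Y\to\Spec S$, with $Y$ regular, such that the
reduced preimage $C=\sum C_i$ of the closed points is a simple normal crossing
divisor. We identify $U:=Y\setminus C$ with the punctured spectrum of $S$.

The matrix $(C_i\cdot C_l)$ is negative definite. A line bundle on a projective
$S$-scheme is ample if it is ample on the closed fibers. We fix an effective
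divisor $Z$ supported on $C$ with $-Z\cdot C_i\geq1$ for all $i$, so that
$\cO(-Z)$ is ample.

A \textit{prolongation} of a vector bundle $E$ on $U$ is a vector bundle on $Y$
restricting to $E$. Reflexive sheaves on $Y$ are locally free, so a prolongation
is the same as a choice of an $\cO_{Y,C_i}$-lattice in the generic fiber of $E$
for each $i$. An inclusion $\cE_1\subseteq\cE_2$ of prolongations is
\textit{elementary} if $\cE_2/\cE_1$ is a vector bundle of constant rank on a
smooth, possibly disconnected, curve $D\subseteq C$. Changing one lattice by
length one is elementary, because the quotient has no embedded points. Hence any
two prolongations are joined by a chain of elementary inclusions, taken in either
direction.

For a vector bundle $\cE$ on $Y$, put
\begin{align*}
\chi_0(\cE)&:=\dim_k H^0(U,\cE)/H^0(Y,\cE)+\dim_k H^1(Y,\cE),\\
\delta(\cE)&:=\tfrac12\bigl(\chi_0(\cE)+\chi_0(\cE^\vee)\bigr).
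\end{align*}
The first number is the local Euler characteristic studied in \cite{Wa,Lan}. Both
are finite and nonnegative.

\begin{defn}
A vector bundle on $Y$ is \textit{numerically flat} if its restriction to every
$C_i$ is semistable of degree zero.
\end{defn}

\section{Numerically Flat Prolongations}

We will find a numerically flat prolongation by minimizing $\delta$. The first
lemma says how $\delta$ changes under an elementary inclusion.

\begin{lemma}\label{elem}
If $\cE_1\subseteq\cE_2$ are prolongations of $E$ with quotient $Q$, then
$\chi_0(\cE_1)-\chi_0(\cE_2)=\chi(Q)$. If the inclusion is elementary, with $Q$ a
bundle on $D$, then
$$
\delta(\cE_1)-\delta(\cE_2)=\deg Q-\tfrac12(\rk Q)D^2.
$$
\end{lemma}
\begin{proof}
The first claim follows from the long exact sequence, since $H^2$ vanishes on $Y$.
In the elementary case $\cE_1^\vee/\cE_2^\vee\cong Q^\vee(D)$. Thus twice the
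difference is $\chi(Q)-\chi(Q^\vee(D))$, and we apply Riemann--Roch on $D$.
\end{proof}

\begin{lemma}\label{sections}
If $\cF$ is numerically flat, then $H^0(U,\cF)=H^0(Y,\cF)$. A bundle on $U$ has at
most one numerically flat prolongation.
\end{lemma}
\begin{proof}
Suppose that a section over $U$ has pole divisor $D\neq0$. Since $D^2<0$, some
component $C_i$ of $D$ has $D\cdot C_i<0$. We obtain a nonzero section of
$\cF(D)|_{C_i}$, which is semistable of negative degree. This is impossible. For
uniqueness, apply the first claim to the identity section of
$\cF_1^\vee\otimes\cF_2$ and of $\cF_2^\vee\otimes\cF_1$.
\end{proof}

For the rest of this section, $Y$ is a resolved surface over a local ring. The
next lemma is a local form of Kawamata's construction.

\begin{lemma}\label{kummer}
There are finite Galois covers $\pi_N:Y_N\to Y$ by resolved surfaces, with $Y_1=Y$
and with $Y_{N'}$ covering $Y_N$ when $N\mid N'$, having the following local form.
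On completed local rings at a closed point, $\pi_N$ is
$$
k[[x,y]]\subseteq k[[x^{1/N},y^{1/N}]]\quad\text{or}\quad
k[[x,y]]\subseteq k[[x^{1/N},y]],
$$
where $x=0$ is a branch of $C$. At a node of $C$ the first form occurs, with
$C=\{xy=0\}$.
\end{lemma}
\begin{proof}
Choose $n$ so that $\cO(-nZ)$ and all $\cO(-nZ-C_i)$ are globally generated. Take
two general sections of each, and regard them as functions $g_1,\ldots,g_t$. The
nonexceptional parts of their divisors meet $C$ transversally, at distinct smooth
points of $C$. Let $Y_N$ be the normalization of $Y$ in the field obtained by
adjoining all $g_l^{1/N}$.

At a closed point, each $g_l$ is a unit times a monomial in suitable coordinates
$x,y$, and units are $N$th powers in the completion. By our choices, the exponent
vectors generate $\zz^2$ at a node of $\operatorname{div}(g_1\cdots g_t)$ and
$\zz\times0$ at any other point of $C$. This gives the stated local forms.
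\end{proof}

Write $d_N=\deg\pi_N$ and $\pi_N^*C_i=NC_{i,N}$. The curve $C_{i,N}$ is smooth of
degree $d_N/N$ over $C_i$, and $C_{i,N}^2=d_NC_i^2/N^2$. There are $d_N/N^2$
points over each node of $C$.

\begin{lemma}\label{scale}
Let $\phi:Y_{Nn}\to Y_N$ be the covering map. For prolongations $\cE_1,\cE_2$ to
$Y_N$ of the same bundle,
$$
\delta(\phi^*\cE_1)-\delta(\phi^*\cE_2)
=(\deg\phi)\bigl(\delta(\cE_1)-\delta(\cE_2)\bigr).
$$
\end{lemma}
\begin{proof}
We may assume that $\cE_1\subseteq\cE_2$ is elementary, with quotient $Q$ on $D$.
Write $\phi^*D=nD'$. The pulled back inclusion is a composite of $n$ elementary
ones, with quotients $(\phi^*Q)|_{D'}(-jD')$ for $0\leq j<n$. Now add the formulas
of Lemma \ref{elem}, using $\deg(D'/D)=(\deg\phi)/n$ and
$D'^2=(\deg\phi)D^2/n^2$.
\end{proof}

Fix a bundle $E$ of rank $r$ on $U$ and one prolongation $\cE_0$ to $Y$. For a
prolongation $\cF$ of $\pi_N^*E$ to $Y_N$, define
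$$
\Delta(\cF):=\delta(\cE_0)+\frac{\delta(\cF)-\delta(\pi_N^*\cE_0)}{d_N}.
$$
By Lemma \ref{scale}, this number is unchanged by pullback in the tower. It equals
$\delta(\cF)$ when $N=1$.

We now describe the Galois stable prolongations in terms of data on $Y$. Let
$\cE$ be a prolongation of $E$ to $Y$, and choose for each $i$ a full flag of
subbundles
$$
0=V_{i0}\subset V_{i1}\subset\cdots\subset V_{ir}=\cE|_{C_i}.
$$
Put $d_{ij}=\deg(V_{ij}/V_{i,j-1})$. A local basis $e_1,\ldots,e_r$ of $\cE$ is
\textit{adapted} to $C_i$ if $e_1,\ldots,e_j$ restrict to a basis of $V_{ij}$ for
each $j$. At a node $P\in C_i\cap C_l$ there is a basis that is adapted to $C_i$
and, after reordering, to $C_l$. Indeed, two flags in a vector space have a common
adapted basis, and we may extend its vectors along both branches and then to $Y$.
Such a basis pairs each index $(i,j)$ with an index $(l,j')$. We call these $r$
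pairs the \textit{pairs at $P$}.

Let $\Pi$ be the polytope of real vectors $\alpha=(\alpha_{ij})$ satisfying
$1\geq\alpha_{i1}\geq\cdots\geq\alpha_{ir}\geq0$ for all $i$. Define
$$
\beta(\alpha):=\frac12\sum_{i,j}\alpha_{ij}^2C_i^2
+\sum_P\ \sum_{\text{pairs at }P}\alpha_{ij}\alpha_{lj'}.
$$
This quadratic form is negative definite. For if
$a_i=(\sum_j\alpha_{ij}^2)^{1/2}$, then the Cauchy--Schwarz inequality gives
$\beta(\alpha)\leq\frac12(\sum a_iC_i)^2$.

When $\alpha\in\Pi$ and $N\alpha$ is integral, let $\cE_N(\alpha)$ be the
prolongation to $Y_N$ whose lattice along $C_{i,N}$ is spanned by the
$\tau^{-N\alpha_{ij}}e_j$. Here $\tau$ is a local equation of $C_{i,N}$, and the
basis is adapted to $C_i$. The inequalities defining $\Pi$ make this independent
of the adapted basis. Above a node, $\cE_N(\alpha)$ has the basis
$\tau^{-N\alpha_{ij}}\tau'^{-N\alpha_{lj'}}e_j$, where $\tau'$ defines $C_{l,N}$.

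The following lemma contains the usual correspondence between parabolic and
equivariant bundles, and the formula for the parabolic Chern character; compare
\cite{Bi,Moc}.

\begin{lemma}\label{weights}
The Galois stable prolongations of $\pi_N^*E$ to $Y_N$ are exactly the bundles
$\cE_N(\alpha)$, as $\cE$, the flags, and $\alpha$ vary. Moreover,
\begin{equation}\label{energy}
\Delta(\cE_N(\alpha))=\delta(\cE)-\sum_{i,j}d_{ij}\alpha_{ij}-\beta(\alpha).
\end{equation}
\end{lemma}
\begin{proof}
The bundles $\cE_N(\alpha)$ are visibly stable. Conversely, let $L$ be a stable
lattice over the semilocal ring of $Y_N$ along $C_{i,N}$, and let $\mathfrak r$ be
the radical of that ring. Let $L_n$ be the module of invariants in
$\mathfrak r^nL$, so that $L_N=xL_0$ for a uniformizer $x$ of $\cO_{Y,C_i}$. We
claim that
$$
L=\sum_{0\leq n<N}\mathfrak r^{-n}L_n .
$$
This can be checked after strict henselization. There the cover is induced from
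adjoining $x^{1/N}$, and the claim follows by decomposing $L$ into eigenspaces
for the $N$th roots of unity. Take $L_0$ as the lattice of $\cE$. Refine the
filtration $L_n/xL_0$ to a full flag, and give weight $n/N$ to the basis vectors
in $L_n\setminus L_{n+1}$. Doing this for each $i$ proves the first assertion.

Formula (\ref{energy}) holds for $\alpha=0$. Any other $\alpha$ is reached within
$\Pi$ by steps $\alpha\to\alpha'$ that raise one coordinate $\alpha_{ij}$ by $1/N$.
For such a step, $\cE_N(\alpha)\subset\cE_N(\alpha')$ is elementary. The local
bases show that its quotient $Q$ is the pullback of $V_{ij}/V_{i,j-1}$ to
$C_{i,N}$, twisted by $\cO(N\alpha'_{ij}C_{i,N})$ and by $N\alpha_{lj'}$ times each
point over a node $P\in C_i$. Here $(l,j')$ is paired with $(i,j)$ at $P$. Hence
$$
\deg Q-\tfrac12C_{i,N}^2=\frac{d_N}{N}\Bigl(d_{ij}
+\bigl(\alpha'_{ij}-\tfrac1{2N}\bigr)C_i^2+\sum_{P\in C_i}\alpha_{lj'}\Bigr).
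$$
This is $d_N$ times the decrease of the right side of (\ref{energy}) in this step.
Lemma \ref{elem} completes the induction.
\end{proof}

A priori, $\Delta$ might keep decreasing as $N$ grows. The point of the next proof
is that only finitely many quadratic forms $\beta$ occur, so that the best weights
have bounded denominators.

\begin{thm}\label{flat}
Let $Y$ be a resolved surface over a local ring, and let $r\geq1$. There is an
integer $N$ such that, for every bundle $E$ of rank $r$ on $U$, the bundle
$\pi_N^*E$ has a numerically flat prolongation to $Y_N$. This prolongation is
Galois stable, and $N$ may be replaced by any multiple.
\end{thm}
\begin{proof}
For each choice of $\cE$ and flags, let $w(\alpha)$ be the right side of
(\ref{energy}), as a function on all of $\Pi$. The form $\beta$ depends only on
the intersection numbers and the pairings at the nodes. It therefore belongs to a
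finite list that is independent of $E$. Choose $B_0$ with $|\beta|\leq B_0$ on
$\Pi$ for every form on the list.

We first bound $w$ from below. A vertex $\alpha$ of $\Pi$ is integral, so
$w(\alpha)=\delta(\cE_1(\alpha))\geq0$. Thus the affine function $w+\beta$ is at
least $-B_0$ at the vertices, and hence on $\Pi$. It follows that $w\geq-B_0$.

The function $w$ is strictly convex. Its minimum lies in the relative interior of
some face of $\Pi$, and is the unique critical point on the affine span of that
face. This point solves a nonsingular linear system with integer coefficients and
integer constant terms, whose coefficient matrix depends only on $\beta$ and the
face. By Cramer's rule there is one integer $N$, independent of $E$, $\cE$, and
the flags, such that $N$ times the minimum point is integral. The minimum values
therefore lie in $\frac1{2N^2}\zz$. As they are bounded below, one of them is
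least. By Lemma \ref{weights}, we obtain a stable prolongation $\cF$ to $Y_N$ that
minimizes $\Delta$ among all stable prolongations to all the surfaces $Y_{N'}$.

Suppose that $\cF$ has a positive slope on some component of $C_{i,N}$. On each
component, take the part of the Harder--Narasimhan filtration with positive
slopes. The Galois group permutes the components transitively, so we get a stable
subbundle $V\subseteq\cF|_{C_{i,N}}$ of constant rank and positive degree. Let
$\phi:Y_{Nn}\to Y_N$ be the covering map and $D=C_{i,Nn}$. Let
$\cF'\subseteq\phi^*\cF(D)$ be the preimage of $(\phi^*V)|_D(D)$. It is a stable
prolongation, and Lemma \ref{elem} gives
$$
\delta(\phi^*\cF)-\delta(\cF')
=(\deg\phi)\Bigl(\frac{\deg V}{n}+\frac{(\rk V)\,C_{i,N}^2}{2n^2}\Bigr).
$$
This is positive for $n\gg0$, contrary to minimality.

If $\cF$ has a negative slope, let $Q$ be the quotient of $\cF|_{C_{i,N}}$ formed
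by the negative slopes, and let $\cF'$ be the kernel of
$\phi^*\cF\to(\phi^*Q)|_D$. The same formula holds with $-\deg Q$ and $\rk Q$ in
place of $\deg V$ and $\rk V$, and we again have a contradiction. So every slope
is zero. Finally, numerical flatness is preserved by pullback in the tower.
\end{proof}

\section{Convergence of Hilbert--Kunz Multiplicities}

Let $Y$ be any resolved surface. The next lemma resembles the degree bound
in \cite[Lemma 3.3]{Di}: only a bounded range of homogeneous pieces contributes to
$\chi_0$. Let $z$ be the sum of the coefficients of $Z$.

\begin{lemma}\label{window}
There is a constant $b$, depending only on $Z$ and on the genera and intersection
numbers of the $C_i$, with the following property. If $\cG$ has rank $r$ and all
its slopes on all $C_i$ lie in $[-\mu,\mu]$, then
$$
\chi_0(\cG)\leq zr(\mu+b+1)^2,
$$
and $H^0(U,\cG)=H^0(Y,\cG(nZ))$ for $n\geq\mu+b$.
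\end{lemma}
\begin{proof}
Choose divisors $D_l$, for $l\in\zz$, such that $D_0=0$, each $D_{l+1}-D_l$ is a
component $C_{i(l)}$, and $D_{l+z}=D_l+Z$. Put
$$
V_l:=\cG(-D_l)/\cG(-D_{l+1})=\cG(-D_l)|_{C_{i(l)}}.
$$
Filtering by pole order, and using the theorem on formal functions, we get
$$
\dim H^0(U,\cG)/H^0(Y,\cG)\leq\sum_{l<0}h^0(V_l),\qquad
h^1(Y,\cG)\leq\sum_{l\geq0}h^1(V_l).
$$
If $n=\lfloor l/z\rfloor$, then $-D_l\cdot C_{i(l)}$ differs from
$n(-Z\cdot C_{i(l)})$ by a bounded amount, and $-Z\cdot C_{i(l)}\geq1$. By
(\ref{h0}) and Serre duality, there is $b\geq0$ such that the $l$th term in these
sums is at most $r\max\{0,\mu+b-|n|\}$. Both claims follow.
\end{proof}

\begin{lemma}\label{frob}
Suppose that $k$ has characteristic $p$. If $\cE_1,\cE_2$ are prolongations of the
same bundle, then
$$
\chi_0(F^{e*}\cE_1)-\chi_0(F^{e*}\cE_2)
=q^2\bigl(\delta(\cE_1)-\delta(\cE_2)\bigr)+O(q).
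$$
\end{lemma}
\begin{proof}
We may assume that $\cE_1\subseteq\cE_2$ is elementary, with quotient $Q$ on $D$.
Since $F$ is flat, the quotient of the pullbacks has a filtration with factors
$(F_D^{e*}Q)(-jD)$ for $0\leq j<q$. Its Euler characteristic is
$q^2(\deg Q-\frac12(\rk Q)D^2)+O(q)$. Now apply Lemma \ref{elem}.
\end{proof}

A numerically flat bundle need not stay numerically flat under Frobenius after
reduction modulo $p$. However, its slopes remain of size $q/p$, and this is enough
for our main result.

\begin{thm}\label{main}
Let $R$ be a finitely generated $k$-algebra, $m$ a maximal ideal of height two,
and $I$ an $m$-primary ideal. There are a rational number $e_\infty(I)$ and a
constant $B$ such that
$$
0\leq\ehk(I_s)-e_\infty(I)\leq B/p^2
$$
for general $s$, where $p$ is the residue characteristic of $s$.
\end{thm}
\begin{proof}
A prime filtration of $R$ induces a filtration of $R_s$ for general $s$, whose
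factors are domains of the same dimensions. By additivity, we may assume that $R$
is a domain of dimension two. Passing to the normalization and summing over the
maximal ideals above $m$, we may assume that $R$ is normal.

Write $I=(f_1,\ldots,f_n)$, and choose a resolved surface over $R_m$ on which $I$
becomes invertible. Apply Theorem \ref{flat} to the syzygy bundle of the $f_i$. We
obtain a resolved surface $Y'$, over a finite extension $S$ of $R_m$ of some rank
$d$, and an exact sequence
$$
0\to\cK\to\cO_{Y'}^{\,n}\to\cO_{Y'}(-Z_I)\to0,
$$
where $I\cO_{Y'}=\cO_{Y'}(-Z_I)$ and $\cK|_U$ has a numerically flat prolongation
$\cF$. Define
$$
e_\infty(I):=\frac1d\Bigl(\delta(\cK)-\delta(\cF)-\tfrac12Z_I^2\Bigr).
$$
This number is rational.

All these objects are defined over an affine neighborhood of $m$. Spread them out
over $A$, together with a chain of elementary inclusions joining $\cK$ to $\cF$.
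For general $s$, the ring $R_s$ is a domain and $S_s$ is normal of rank $d$ over
it. After localizing above $m_s$, the scheme $Y'_s$ is a resolved surface with the
same genera and intersection numbers. The ranks and degrees in the chain are
unchanged, so $\delta(\cK)-\delta(\cF)$ is unchanged by Lemma \ref{elem}. Since
semistability is open in families \cite[Proposition 2.3.1]{HL}, the bundle $\cF_s$
is numerically flat. We fix such an $s$ and omit it from the notation.

Pulling back the sequence by $F^e$ gives an exact sequence
$$
0\to H^0(\cO(-qZ_I))/I^{[q]}S\to H^1(F^{e*}\cK)\to H^1(\cO)^n
\to H^1(\cO(-qZ_I))\to0.
$$
Sections of $F^{e*}\cK$ over $U$ are syzygies over $S$, so they extend to $Y'$.
Therefore
$$
\dim S/I^{[q]}S=\chi_0(F^{e*}\cK)+\chi_0(\cO(-qZ_I))-n\chi_0(\cO).
$$
By Lemma \ref{elem} and Riemann--Roch,
$\chi_0(\cO(-qZ_I))=-\frac12q^2Z_I^2+O(q)$. Applying Lemma \ref{frob} to $\cK$ and
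$\cF$, we find that
\begin{equation}\label{hk}
d\,\bigl(\ehk(I_s)-e_\infty(I)\bigr)=\lim_{e\to\infty}\chi_0(F^{e*}\cF)/q^2 .
\end{equation}
In particular, the left side is nonnegative.

Let $r=\rk\cF$, and let $c$ be the largest of the bounds in Theorem \ref{SB} for
rank $r$ on the exceptional curves. Applying that theorem to Harder--Narasimhan
factors gives $\mu_{\max}(F^*V)\leq p\mu_{\max}(V)+c$ for every bundle $V$ of rank
$r$ on such a curve. By induction and duality, the slopes of $F^{e*}\cF$ have
absolute value at most
\begin{equation}\label{slopes}
c(1+p+\cdots+p^{e-1})\leq 2cq/p.
\end{equation}
By Lemma \ref{window}, the right side of (\ref{hk}) is at most $4zrc^2/p^2$. None
of $z$, $r$, and $c$ depends on $s$.
\end{proof}

\section{An Application to Solid Closure}

Let $(R,m)$ be a complete local domain of dimension two with coefficient field
$k$. Let $M$, $\Phi$, $u$, $T$, and $v$ be as in Section 2.2. On the punctured
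spectrum $U$ of a normal finite extension $S$ of $R$, put
$$
G:=\ker\bigl((\Phi,-\tilde u):\cO_U^{\,n+1}\to\cO_U^{\,h}\bigr).
$$
This is a subbundle of $\cO_U^{\,n+1}$, since $U$ is regular of dimension one. By
Theorem \ref{flat}, we may choose $S\subseteq R^+$ and a resolved surface $Y$ over
$S$ such that $G$ has a numerically flat prolongation $\cG$. By Lemma
\ref{sections}, the $n+1$ coordinates extend to maps $\cG\to\cO_Y$. We call the
last one $\lambda$.

The construction of multisections in the next proof adapts the one that Brenner
and St\"abler use on curves.

\begin{thm}\label{closure}
With this notation, the following are equivalent:
\begin{enumerate}
\item[(i)] $u\in0^\star_M$.
\item[(ii)] $\lambda:\cG\to\cO_Y$ is surjective.
\item[(iii)] $u\in0^\dagger_M$.
\end{enumerate}
Consequently $N^\star_M=N^\dagger_M$ for all finitely generated $R$-modules
$N\subseteq M$, and dagger closure does not depend on $v$.
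\end{thm}
\begin{proof}
(i)$\Rightarrow$(ii). There is a nonzero functional $\theta:T\to R$. Precomposing
with a multiplication, we may assume that $\theta(1)\neq0$. Extend $\theta$ to an
$S$-linear map $S\otimes T\to S$. For a form $P(t_1,\ldots,t_n,\lambda)$ of degree
$j$, put
$$
\theta_j(P):=\theta\bigl(P(t_1,\ldots,t_n,1)\bigr).
$$
This functional kills the multiples of the linear forms defining $G$. Its target
is torsion-free, so it induces a map $\Sym^jG^\vee\to\cO_U$. The dual of
$\Sym^j\cG^\vee$ is numerically flat. By Lemma \ref{sections}, the map extends to
$\theta_j:\Sym^j\cG^\vee\to\cO_Y$, and $\theta_j(\lambda^j)=\theta(1)$. If
$\lambda$ vanished at a point $y\in Y$, then $\theta(1)$ would lie in every power
of the maximal ideal of $\cO_{Y,y}$, which is impossible.

(ii)$\Rightarrow$(iii). Let $\rk\cG=\rho+1$. If $\rho=0$, then $\lambda$ is an
isomorphism and $1\otimes u=0$, so assume that $\rho\geq1$. Let $\pp\to Y$ be the
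bundle of lines in $\cG$, with tautological subbundle $\xi^{-1}\subseteq\cG$. The
map $\lambda$ gives a section $\sigma$ of $\xi$, which vanishes on a hyperplane in
each fiber. Put $L=\cO(-Z)$, and let $y$ be a closed point in the closure of the
center of $v$ on $Y$.

On $\pp_i:=\pp|_{C_i}$, the class $\xi$ is nef and $\xi^{\rho+1}=0$. For every
$j\geq1$, the class $j\xi+L$ is thus ample on each $\pp_i$, and hence on $\pp$.
Let $X$ be the intersection of $\rho$ general members of a very ample multiple
$l(j\xi+L)$. By Bertini's theorem, $X_i:=X\cap\pp_i$ is an irreducible curve, and
$\sigma$ has no zero on the fiber of $X$ over $y$. We compute
$$
L\cdot X_i=l^\rho j^\rho(L\cdot C_i),\qquad
\xi\cdot X_i=l^\rho\rho j^{\rho-1}(L\cdot C_i).
$$
The first number is positive, so $X\to Y$ is finite; it is also surjective. The
two formulas together show that $(\rho+1)L-j\xi$ is ample on $X$.

Replace $X$ by a reduced component dominating $Y$, and embed its function field in
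the fraction field of $R^+$, over that of $Y$. The center of $v$ on $X$
specializes to a point over $y$, so $\sigma$ does not vanish there. For some
$l'\geq1$, choose a section $g$ of $l'((\rho+1)L-j\xi)$ that does not vanish there
either. Then $g\sigma^{l'j}$ is a section of $L^{l'(\rho+1)}\subseteq\cO_X$, and so
is an element of $R^+$. Let $a$ be an $(l'j)$th root of it. We have
$$
v(a)=(\rho+1)\,v(Z)/j,
$$
where $v(Z)$ is the value of a local equation of $Z$ at the center of $v$.

Let $X'$ be the normalization of $X$ in the field generated by $a$. The rational
section $a/\sigma$ of $\xi^{-1}$ is regular on $X'$, because a power of it is $g$.
It is a section of $\cG$ whose last coordinate is $a$. Its other coordinates lie
in $H^0(X',\cO)\subseteq R^+$. Thus $a\tilde u\in\Phi(R^+)^n$, and $v(a)\to0$ as
$j\to\infty$.

(iii)$\Rightarrow$(i). Let $x,y$ be a system of parameters of $R$, and suppose
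that $H^2_m(T)=0$. Then $(xy)^j\in(x^{j+1},y^{j+1})T$ for some $j$. Represent the
two coefficients by polynomials of degree at most $l$, with $l\geq1$. If $a\neq0$
and $a\tilde u=\Phi t'$ with $t'\in(R^+)^n$, then substituting $t=t'/a$ gives
$$
a^l(xy)^j\in(x^{j+1},y^{j+1})R^+.
$$
The ring $R^+$ is a union of normal domains of dimension two, so $x,y$ is a
regular sequence on it. Hence $a^l\in(x,y)R^+$. This bounds $v(a)$ away from zero,
contrary to (iii).
\end{proof}

Theorems \ref{main} and \ref{closure} are linked by the following criterion, which
Brenner \cite{Br} proved for homogeneous ideals in graded rings.

\begin{cor}\label{criterion}
Let $R$ be a normal affine $k$-domain of dimension two, $m$ a maximal ideal, $I$
an $m$-primary ideal, and $f\in m$. Then $f\in(I\widehat{R_m})^\star$ if and only
if $e_\infty(I)=e_\infty(I+(f))$.
\end{cor}
\begin{proof}
Use Theorem \ref{flat} to construct $S$, $Y$, $\cG$, and $\lambda$ over $R_m$, for
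the element $f$ of $R/I$. The bundle $\cG$ is Galois stable, and the Galois group
permutes the maximal ideals of $S$ transitively. Applying Theorem \ref{closure}
after completion, we see that $f$ is in the solid closure if and only if $\lambda$
is surjective.

Now reduce modulo $p$ as in Theorem \ref{main}. We have
$(I+(f))^{[q]}S/I^{[q]}S\cong S/J_q$, where $J_q$ is the image of
$H^0(U,F^{e*}\cG)$ under $F^{e*}\lambda$. If $\lambda$ is surjective, then its
kernel $\cF$ is numerically flat and $\dim S/J_q\leq h^1(F^{e*}\cF)$. By
(\ref{slopes}) and Lemma \ref{window}, the two Hilbert--Kunz multiplicities differ
by $O(1/p^2)$. Their limits therefore agree.

Otherwise $\lambda$ vanishes at a point of $C$. A section of a semistable bundle
of degree zero is either zero or nowhere zero. By connectedness of the fibers and
Galois symmetry, $\lambda$ vanishes along all of $C$. So $F^{e*}\lambda$ vanishes
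along $qC\geq(q/z)Z$. By Lemma \ref{window} and (\ref{slopes}), with $c$ now taken
for the rank of $\cG$, the sections of $F^{e*}\cG$ over $U$ have poles at most
$(2cq/p+b+1)Z$. For $p$ large and $q\gg0$, it follows that
$J_q\subseteq H^0(\cO(-jZ))$ with $j=\lfloor q/2z\rfloor$. This ideal has colength
$-\frac12j^2Z^2+O(j)$, by Lemma \ref{elem} and Serre vanishing. The multiplicities
thus differ by at least a positive constant independent of $p$.
\end{proof}

\section{Inhomogeneous Modules Over Graded Rings}

In this section $R$ is a normal standard graded $k$-domain of dimension two, $m$
is its homogeneous maximal ideal, and $X=\Proj R$. Solid closure is taken over the
completion. Let $S=R^{+\GR}$ be the subring of $R^+$ spanned by the homogeneous
elements. Its elements of rational degree $j$ are the sections of $\cO(j)$ on
finite covers of $X$ where this line bundle is defined. The \textit{order} of an
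element of $S$ is the least degree occurring in it. Using $S$ and the order in
place of $R^+$ and $v$ defines the \textit{graded dagger closure}
$0_M^{\dagger\GR}$ of \cite{BS}.

Theorem \ref{closure} produces inhomogeneous multipliers. We show that multipliers
from $S$ suffice for all finite length modules. The homogeneous facts that we need
are essentially in \cite{BS} and \cite{RSS}, and we include a proof in the form
required.

\begin{lemma}\label{homog}
\textup{(i)} If $f\in S_{\geq2n}$, then $af\in m^nS$ for elements $a\in S$ of
arbitrarily small order.

\textup{(ii)} If $M$ is a graded module of finite length, then
$0^\star_M\subseteq0_M^{\dagger\GR}$.
\end{lemma}
\begin{proof}
Let $\cG$ be a nef bundle on a finite cover of $X$, let $\lambda:\cG\to\cO$ be
nonzero, and let $\varepsilon>0$ be rational. We claim that, on a further cover,
$\cG(\varepsilon)$ has a section not killed by $\lambda$. Indeed,
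$\cG(\varepsilon)$ is ample on a cover where it is defined. By Theorem \ref{CF},
on a further cover some ample line bundle maps to it with nonzero image under
$\lambda$. That line bundle acquires a nonzero section after we extract a root of
a section of one of its powers.

(i) We may assume that $f$ is homogeneous of degree $j\geq2n$. Let $x,y$ be linear
parameters of $R$. The kernel of $(x^n,y^n,f):\cO(j-n)^2\oplus\cO\to\cO(j)$ is an
extension of $\cO$ by $\cO(j-2n)$, and so is nef. Apply the claim to its last
coordinate.

(ii) The submodule $0^\star_M$ is stable under the action of $k^*$, and so is
graded. We may thus assume that $u\in0^\star_M$ is homogeneous, of degree zero
after a shift, and that $\Phi$ is homogeneous. Let $\cG$ be the kernel of
$(\Phi,-\tilde u)$ on $X$, with last coordinate $\lambda:\cG\to\cO_X$. Choose a
functional $\theta:T\to\widehat R$ with $\theta(1)\neq0$, and replace it by a
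homogeneous component, of degree $l$ say, with the same property. As in Theorem
\ref{closure}, we obtain maps $\Sym^j\cG^\vee\to\cO_X(l)$ sending $\lambda^j$ to
$\theta(1)$.

Let $\cG'\subseteq\cG$ be the part of the Harder--Narasimhan filtration with
nonnegative slopes. If $\lambda$ vanished on $\cG'$, it would be a section of
$\cH=(\cG/\cG')^\vee$, whose slopes are positive. We would then have nonzero maps
$\Sym^j\cH\to\cO_X(l)$ for all $j$, which is impossible. So the claim applies to
$\cG'$, and gives an element of degree $\varepsilon$ killing $1\otimes u$.
\end{proof}

The proof of the last theorem is that of \cite[Proposition 3.4 and Theorem
3.5]{Di}, modified to keep track of small multipliers.

\begin{thm}
If $N\subseteq M$ are finitely generated $R$-modules, not necessarily graded, and
$M/N$ is killed by a power of $m$, then $N^\star_M=N_M^{\dagger\GR}$.
\end{thm}
\begin{proof}
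We may assume that $N=0$ and $m^nM=0$. The inclusion
$0^{\dagger\GR}_M\subseteq0^\star_M$ is proved exactly as (iii)$\Rightarrow$(i) in
Theorem \ref{closure}, with homogeneous parameters.

Suppose that $u\in0^\star_M\setminus0_M^{\dagger\GR}$, and put $J=S_{\geq2n}$. By
Lemma \ref{homog}(i), every element of $J(S\otimes M)$ is killed by elements of
arbitrarily small order. Hence the annihilator of the image $\overline u$ of $u$
in $(S/J)\otimes M$ lies in $S_{\geq\varepsilon}$ for some $\varepsilon>0$. Set
$$
V:=S/S_{\geq\varepsilon},\qquad W:=\Hom_k(S/J,V).
$$
Then $W$ is an injective $S/J$-module, and $V$ embeds in $W$ by sending an element
to the map that multiplies it. The map $S\overline u\to V$ with
$\overline u\mapsto1$ therefore extends to $(S/J)\otimes M\to W$. We obtain an
$R$-linear map $\psi:M\to W$ such that the annihilator of $\psi(u)$ in $S$ is
exactly $S_{\geq\varepsilon}$.

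Group the degrees in $S/J$ by their integer parts. Only $2n$ groups occur, so this
makes $W$ a $\zz$-graded $R$-module, with $V$ placed in degree zero. Let
$M'\subseteq W$ be generated over $R$ by the homogeneous components of the images
of finitely many generators of $M$. This is a graded module of finite length
containing $\psi(M)$, and $\psi(u)\in0^\star_{M'}$. By Lemma \ref{homog}(ii),
elements of arbitrarily small order kill $1\otimes\psi(u)$ in $S\otimes M'$. They
then kill $\psi(u)$ in the $S$-module $W$, which is a contradiction.
\end{proof}

\end{document}
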